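\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\sxc}{sxc}

\begin{document}

\title[Lifts of the Voronoi cell of a random lattice]
{Polyhedral and spectrahedral lifts of the Voronoi cell of a random lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $L$ be a lattice of covolume one in $\R^n$ such that neither $L$ nor its dual
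has many more nonzero points in any ball about the origin than the volume of that ball.
We prove that every spectrahedral lift of the Voronoi cell of $L$, or of a convex set
close to it, has size exponential in $n$.
Hence the linear and the semidefinite extension complexity of the Voronoi cell
of a random lattice are both $2^{\Theta(n)}$.
This answers two questions of Schymura, Seidel and Weltge.
\end{abstract}

\maketitle

\section{Introduction}

The Voronoi cell $V(L)$ of a lattice $L\subset\R^n$ is a polytope with at most
$2(2^n-1)$ facets (see \cite{ConwaySloane99}).
A polytope $K$ with many facets may be a projection of a polytope with few facets.
The least number of facets of such a lift is the extension complexity $\xc(K)$.
If one also allows affine sections of the cone of positive semidefinite matrices as lifts,
one obtains the semidefinite extension complexity $\sxc(K)\le\xc(K)$
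(see \cite{FMPTW15}, \cite{GPT13}, \cite{Yannakakis91}).
Schymura, Seidel and Weltge \cite{SSW23} began the study of these numbers for Voronoi cells.
They found small lifts for root lattices and their duals, and they constructed
lattices with $\xc(V(L))\ge2^{\Omega(n/\log n)}$ and lattices with
$\sxc(V(L))\ge2^{\Omega(n^{1/13})}$.
They asked whether $\xc(V(L))$ can be as large as $2^{\Omega(n)}$, and how large it is
for a random lattice.

In this paper, we answer both questions, for spectrahedral as well as polyhedral lifts.
We show that
\[
\xc(V(L))=2^{\Theta(n)}\quad\text{and}\quad\sxc(V(L))=2^{\Theta(n)}
\]
with probability $1-2^{-\Omega(n)}$ when $L$ is a Haar random lattice of covolume one,
a random even unimodular lattice, or a random sublattice of $\Z^n$ of large prime index
(Theorem \ref{thm:random}).
The lower bound remains true for every convex set between $V(L)$ and $(1+\kappa)V(L)$,
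where $\kappa>0$ is an absolute constant.
It comes from a deterministic statement (Theorem \ref{thm:main}), whose only hypothesis
is an upper bound on the numbers of points of $L$ and of its dual lattice $L^\circ$ in balls.

Let us describe the argument.
We place a small copy of the cube $\Omega=\{\pm1\}^n$ near the boundary of $V(L)$,
in such a way that almost all of its vertices lie in $V(L)$.
Each lattice point near the center of the cube gives a linear inequality valid on $V(L)$,
together with a sign vector $z\in\Omega$.
For a small constant $\rho$, these inequalities are violated on average at the
corresponding points $\rho z$ inside the cube.
There are $e^{\Theta(\rho^2n)}$ such lattice points.
By Poisson summation and the hypothesis on $L^\circ$, their sign vectors are
equidistributed with respect to all polynomials of degree $O(\rho^4n)$.

On the other hand, a lift of size $k$ gives a function $G$ on $\Omega$ whose values are
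positive semidefinite matrices of size at most $k+1$.
Let $T_\rho$ be the noise operator on $\Omega$.
Our main tool (Theorem \ref{thm:approx}) says that $T_\rho G$ is exponentially close to a
polynomial of degree $O(\rho^4n)$ whose values are again positive semidefinite.
The estimate does not depend on the size of the matrices.
Evaluating this polynomial at the sign vectors, we find that $k$ must be large enough
to make up for the exponentially small error.
The argument succeeds because $\rho^4\log(1/\rho)$ is much smaller than $\rho^2$.

A reason for studying these lifts comes from the closest vector problem.
Given the Voronoi cell, this problem can be solved by walking through the Voronoi tiling
\cite{MV13}, and the aim of \cite{SSW23} was to see whether the cell has a short description
that could be stored in place of its facets.
Our result shows that for a typical lattice there is no such description by a linear or
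semidefinite program, however much time is spent on finding it.

The lower bounds of \cite{SSW23} are obtained by building a lattice around a stable set polytope
and applying the theorems of G\"o\"os, Jain and Watson \cite{GJW18} and of
Lee, Raghavendra and Steurer \cite{LRS15}.
The counting arguments for $0/1$-polytopes in \cite{BDP15}, \cite{Rothvoss13}
need doubly exponentially many polytopes, whereas a lattice has only $n^2$ real parameters.
Neither method applies directly to a random lattice, and we know of no earlier
superpolynomial bound in that case.
The plan of replacing the factors of a slack matrix by nonnegative functions of low degree
is due to \cite{CLRS16}, \cite{LRS15} (see also \cite{KMR17}), and our truncation of a planted
distribution is in the spirit of pseudo-calibration \cite{BHKKMP19}.
The matrix $X$ in the proof of Lemma \ref{lem:twopoint} is the midpoint of a
Bures--Wasserstein geodesic (see \cite{BJL19}).

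The sections are arranged in the following way.
Section \ref{Sect2} contains background on lattices (Section \ref{Sect2.1}) and on lifts
(Section \ref{Sect2.2}).
Section \ref{Sect3} concerns matrix valued functions on the cube.
We prove the approximation theorem in Section \ref{Sect3.1} and derive a criterion for large
semidefinite extension complexity in Section \ref{Sect3.2}.
In Section \ref{Sect4}, we turn to Voronoi cells.
The cube is placed in Section \ref{Sect4.1}, and the lower bound is proved in
Section \ref{Sect4.2}.
In Section \ref{Sect5}, we check the hypothesis of that bound for the three models of a
random lattice.

\section{Preliminaries}\label{Sect2}

In this section, we fix notation and collect the standard facts that we need.
We write $|x|$ for the Euclidean norm of $x\in\R^n$ and $|x|_1$ for its $\ell_1$-norm.
The cone of real positive semidefinite $k\times k$ matrices is denoted by $\Sy_+^k$.
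For a matrix $M$, $\|M\|=(\tr M^tM)^{1/2}$ is the Frobenius norm.
Note that $\|M\|\le\tr M$ and $\tr MM'\ge0$ for $M,M'\in\Sy_+^k$.

\subsection{Lattices and Voronoi cells}\label{Sect2.1}

Let $B(r)$ be the closed ball of radius $r$ about the origin in $\R^n$, and let $R=R_n$ be the
radius for which $\vol B(R)=1$. Then
\begin{equation}\label{eq:R}
\vol B(r)=(r/R)^n,\qquad
R^2=\frac{\Gamma(n/2+1)^{2/n}}{\pi}\ge\frac{n}{2\pi e}.
\end{equation}

All lattices have full rank. For a lattice $L\subset\R^n$, we denote its covolume by $\det L$
and its dual lattice by $L^\circ$. The \emph{Voronoi cell} of $L$ is
\[
V(L)=\{x\in\R^n\mid 2\la v,x\ra\le|v|^2\text{ for all }v\in L\}.
\]
Thus $x\notin V(L)$ if and only if the open ball with center $x$ and radius $|x|$ contains a
point of $L$, which is then nonzero.
Up to a null set, $V(L)$ is a fundamental domain for $L$.
Its inradius is $\lambda_1(L)/2$, where $\lambda_1(L)$ is the length of a shortest nonzero vector,
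and its circumradius is the covering radius $\mu(L)$.
By Banaszczyk's transference theorem \cite{Banaszczyk93},
\begin{equation}\label{eq:transference}
\mu(L)\,\lambda_1(L^\circ)\le n/2 .
\end{equation}

Let $f$ be a bounded measurable function on $\R^n$ with bounded support, and let
$\widehat f(w)=\int f(x)e^{-2\pi\sqrt{-1}\la w,x\ra}dx$.
We use Poisson summation in its $L^2$ form, that is, Parseval's identity on $\R^n/L$:
\begin{equation}\label{eq:poisson}
\int_{V(L)}\Big|\sum_{v\in L}f(v-x)-\frac{\widehat f(0)}{\det L}\Big|^2dx
=\frac{1}{\det L}\sum_{w\in L^\circ\setminus\{0\}}|\widehat f(w)|^2 .
\end{equation}

Let $N_L(r)$ be the number of nonzero points of $L$ in $B(r)$.
For $A\ge1$, we say that a lattice $L$ of covolume one is \emph{$A$-bounded} if
\[
N_L(r)\le A\vol B(r)\quad\text{for all }r>0 .
\]

\subsection{Lifts and factorizations}\label{Sect2.2}

A \emph{spectrahedral lift of size $k$} of a convex set $K\subset\R^n$ is a representation
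\[
K=\pi(\Sy_+^k\cap\mathcal A),
\]
where $\mathcal A$ is an affine space of symmetric matrices and $\pi$ is an affine map.
The least possible $k$ is denoted by $\sxc(K)$; it is $\infty$ if there is no lift.
This number is invariant under invertible affine maps.
A polytope with $k$ facets is affinely isomorphic to a section of the cone of nonnegative
diagonal $k\times k$ matrices. Hence
\begin{equation}\label{eq:upper}
\sxc(V(L))\le\xc(V(L))\le2(2^n-1).
\end{equation}

The next lemma combines the factorization theorem of \cite{FMPTW15}, \cite{GPT13} with a
rescaling of the kind introduced in \cite{BDP15}. We give a proof of the form that we use.

\begin{lemma}\label{lem:factor}
Suppose that $K$ has a spectrahedral lift of size $k$.
Let $\mathcal X$ be a nonempty finite subset of $K$, and let $\ell_i$ $(i\in I)$ be affine
functions such that $\ell_i\ge0$ on $K$ and $\ell_i\le1$ on $\mathcal X$.
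Then there are positive semidefinite matrices $F_i$ $(i\in I)$ and $G_x$ $(x\in\mathcal X)$
of a common size such that
\[
\ell_i(x)=\tr F_iG_x,\qquad\|F_i\|\le1,\qquad\|G_x\|\le k+1 .
\]
\end{lemma}

\begin{proof}
The range of a matrix of maximal rank in $\Sy_+^k\cap\mathcal A$ contains the range of every
matrix in this set.
Restricting to that range, which can only decrease $k$, we may assume that $\mathcal A$ contains
a positive definite matrix.
By semidefinite programming duality, there are $F_i'\in\Sy_+^k$ and $c_i\ge0$ with
$\ell_i(\pi(Y))=\tr F_i'Y+c_i$ for all $Y\in\mathcal A$.
Choose $Y_x\in\Sy_+^k\cap\mathcal A$ with $\pi(Y_x)=x$.
The block diagonal matrices $F_i=F_i'\oplus(c_i)$ and $G_x=Y_x\oplus(1)$ satisfy
$\ell_i(x)=\tr F_iG_x$.

Compress all these matrices to the sum of the ranges of the $G_x$, which has some dimension
$k'\le k+1$.
Let $\overline G$ be a matrix of maximal determinant in the convex hull of the $G_x$.
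It is positive definite.
Replacing $G_x$ by $\overline G^{-1/2}G_x\overline G^{-1/2}$ and $F_i$ by
$\overline G^{1/2}F_i\overline G^{1/2}$, we may assume that $\overline G$ is the identity
matrix.
The derivative of $\log\det((1-t)\overline G+tG_x)$ at $t=0$ is $\tr G_x-k'$, and it is not
positive. Thus $\|G_x\|\le\tr G_x\le k+1$.
Moreover, $\|F_i\|\le\tr F_i\overline G\le\max_{x\in\mathcal X}\ell_i(x)\le1$.
\end{proof}

\section{Matrix valued functions on the cube}\label{Sect3}

In this section, we approximate a smoothed positive semidefinite function by one of low degree,
and we apply the result to lifts.

Let $\Omega=\{\pm1\}^n$ with the uniform probability measure, and let
$\chi_S(y)=\prod_{j\in S}y_j$ for $S\subset[n]=\{1,\ldots,n\}$.
A matrix valued function on $\Omega$ has a unique expansion $G=\sum_S\chi_SG_S$.
Its \emph{degree} is the largest $|S|$ with $G_S\ne0$. We set
\[
\|G\|_2^2=\E_y\|G(y)\|^2=\sum_S\|G_S\|^2,\qquad
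T_\rho G=\sum_S\rho^{|S|}\chi_SG_S
\]
(see \cite{ODonnell14}), and we write $G^{\le j}$ for the sum of the terms with $|S|\le j$.
If $\ell$ is an affine function on $\R^n$, then $T_\rho\ell(z)=\ell(\rho z)$.
The number of subsets of $[n]$ with at most $j$ elements is denoted by $D(j)$.

\subsection{Approximation by positive semidefinite polynomials}\label{Sect3.1}

Fix $0<\rho\le1/3$ and set $\theta=\sqrt2\,\rho$. We begin with the case of one variable.

\begin{lemma}\label{lem:twopoint}
For any $G_+,G_-\in\Sy_+^k$, there is $Y\in\Sy_+^{2k}$ with $k\times k$ blocks
$Y_{00},Y_{01},Y_{10},Y_{11}$ such that
\begin{equation}\label{eq:twopoint}
Y_{00}+\theta z(Y_{01}+Y_{10})+\theta^2Y_{11}
=\frac{1+\rho z}{2}G_++\frac{1-\rho z}{2}G_-\quad\text{for }z=\pm1
\end{equation}
and $\|Y\|^2\le\frac12(\|G_+\|^2+\|G_-\|^2)$.
\end{lemma}

\begin{proof}
By compactness, it is enough to treat positive definite $G_\pm$. Set
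\[
M=\tfrac12(G_++G_-),\qquad\Delta=\tfrac12(G_+-G_-),\qquad P_\pm=M\pm\rho\Delta,
\]
and $\lambda=(1+\rho)/(1-\rho)$.
The matrices $P_\pm$ are the two values of the right hand side of \eqref{eq:twopoint}.
Hence they are positive definite, and both $\lambda P_+-P_-$ and $\lambda P_--P_+$ are
positive semidefinite.
The positive definite matrix
\[
C=P_+^{-1/2}\big(P_+^{1/2}P_-P_+^{1/2}\big)^{1/2}P_+^{-1/2}
\]
satisfies $CP_+C=P_-$.
If $Cu=tu$ with $u\ne0$, then $t^2\la u,P_+u\ra=\la u,P_-u\ra$, and so
$\lambda^{-1}\le t^2\le\lambda$.
In particular $\lambda^{-1}\le t\le\lambda$.
Therefore the eigenvalues of the symmetric matrix $J=(I-C)(I+C)^{-1}$ lie in $[-\rho,\rho]$.

Let $X=\frac14(I+C)P_+(I+C)$.
Since $I+J=2(I+C)^{-1}$ and $I-J=2C(I+C)^{-1}$, we have $(I\pm J)X(I\pm J)=P_\pm$. That is,
\begin{equation}\label{eq:XJ}
X+JXJ=M,\qquad JX+XJ=\rho\Delta .
\end{equation}
Hence the positive semidefinite matrix
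\[
Y=\begin{pmatrix}I\\ \theta^{-1}J\end{pmatrix}X\begin{pmatrix}I&\theta^{-1}J\end{pmatrix}
=\begin{pmatrix}X&\theta^{-1}XJ\\ \theta^{-1}JX&\theta^{-2}JXJ\end{pmatrix}
\]
satisfies \eqref{eq:twopoint}.

It remains to bound the blocks.
Since $X$ and $JXJ$ are positive semidefinite, the first equation in \eqref{eq:XJ} gives
$\|X\|\le\|M\|$. The second equation gives
\[
\rho^2\|\Delta\|^2=2\|JX\|^2+2\|X^{1/2}JX^{1/2}\|^2\ge2\|JX\|^2 .
\]
We also have $\|JXJ\|\le\rho\|JX\|$. Consequently,
\[
\|Y\|^2\le\|M\|^2+\Big(\frac{\rho^2}{\theta^2}+\frac{\rho^4}{2\theta^4}\Big)\|\Delta\|^2
=\|M\|^2+\frac58\|\Delta\|^2 .
\]
Since $\|M\|^2+\|\Delta\|^2=\frac12(\|G_+\|^2+\|G_-\|^2)$, the lemma follows.
\end{proof}

The lemma holds for matrices of every size, so it can be applied to one variable after another.

\begin{proposition}\label{prop:gram}
For any $G:\Omega\to\Sy_+^k$, there is a positive semidefinite matrix
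$Y=(Y_{S,S'})_{S,S'\subset[n]}$ with $k\times k$ blocks such that $\|Y\|\le\|G\|_2$ and
\begin{equation}\label{eq:gram}
T_\rho G=\sum_{S,S'\subset[n]}\theta^{|S|+|S'|}\chi_S\chi_{S'}Y_{S,S'} .
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $n$, for all $k$ simultaneously. For $n=0$, take $Y=G$.
Let $n\ge1$.
For each $y'\in\{\pm1\}^{n-1}$, apply Lemma \ref{lem:twopoint} to $G_\pm=G(y',\pm1)$, and call the
resulting matrix $G'(y')\in\Sy_+^{2k}$.
Then $\|G'\|_2\le\|G\|_2$.
The right hand side of \eqref{eq:twopoint} is the noise operator in the last variable.
Applying the noise operator in the other variables to both sides, we obtain
\[
T_\rho G(z',z)=\begin{pmatrix}I&\theta zI\end{pmatrix}(T_\rho G')(z')
\begin{pmatrix}I\\ \theta zI\end{pmatrix}.
\]
By the induction hypothesis, $T_\rho G'$ has an expression \eqref{eq:gram} with a positive
semidefinite matrix $Y$ of norm at most $\|G'\|_2$, whose $2k\times2k$ blocks are indexed by
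$S,S'\subset[n-1]$.
Divide each block into four, with rows indexed by $S$, $S\cup\{n\}$ and columns indexed by
$S'$, $S'\cup\{n\}$. This gives \eqref{eq:gram} for $G$.
\end{proof}

\begin{theorem}\label{thm:approx}
Let $0<\rho\le1/3$ and let $d$ be a positive integer.
For any $G:\Omega\to\Sy_+^k$, there is $H:\Omega\to\Sy_+^k$ of degree at most $2d$ such that
\[
\|T_\rho G-H\|_2^2\le2^{-d}e^{16\rho^4n}\|G\|_2^2 .
\]
\end{theorem}

\begin{proof}
Let $Y$ be as in Proposition \ref{prop:gram}, and let $H$ be the sum of the terms of
\eqref{eq:gram} with $|S|\le d$ and $|S'|\le d$.
Then $H$ has degree at most $2d$.
Each value of $H$ has the form $BYB^t$ for some matrix $B$, so it is positive semidefinite.

For $U\subset[n]$, let $\mathcal P_U$ be the set of pairs $(S,S')$ with symmetric difference
$S\triangle S'=U$ and $\max(|S|,|S'|)>d$.
The coefficient of $\chi_U$ in $T_\rho G-H$ is
$\sum_{\mathcal P_U}\theta^{|S|+|S'|}Y_{S,S'}$.
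By the Cauchy--Schwarz inequality, its squared norm is at most
\[
\Big(\sum_{\mathcal P_U}\theta^{2(|S|+|S'|)}\Big)\Big(\sum_{\mathcal P_U}\|Y_{S,S'}\|^2\Big).
\]
An element of $U$ belongs to exactly one of $S$ and $S'$, and any other element of $[n]$ belongs to
both or to neither. Hence the first factor is at most
\[
2^{-d}\sum_{S\triangle S'=U}(2\theta^2)^{|S|+|S'|}
=2^{-d}(4\theta^2)^{|U|}(1+4\theta^4)^{n-|U|}\le2^{-d}e^{16\rho^4n},
\]
where we used $4\theta^2=8\rho^2\le1$.
Summing over $U$ and using $\|Y\|\le\|G\|_2$, we obtain the assertion.
\end{proof}

\subsection{A criterion for large lifts}\label{Sect3.2}

For a nonempty finite set $I$, we write $\E_{i\in I}$ for the average over $I$.

\begin{proposition}\label{prop:criterion}
Let $0<\rho\le1/3$, $0<\gamma\le1$, and let $d$ be a positive integer.
Let $K\subset\R^n$ be a convex set.
Suppose that points $z_i\in\Omega$ and affine functions $\ell_i$, indexed by a nonempty finite
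set $I$, are given and that the following conditions hold.
\begin{enumerate}
\item[(1)] $\PP_{y\in\Omega}(y\notin K)\le\gamma/(2D(2d))$.
\item[(2)] $\E_{i\in I}\,q(z_i)^2\le2\|q\|_2^2$ for every $q:\Omega\to\R$ of degree at most $2d$.
\item[(3)] $\ell_i\ge0$ on $K$ and $|\ell_i|\le1$ on $\Omega$ for every $i\in I$.
\item[(4)] $\E_{i\in I}\,\ell_i(\rho z_i)\le-\gamma$.
\end{enumerate}
Then
\[
\sxc(K)+1\ge\frac{\gamma}{3}\,2^{d/2}e^{-8\rho^4n}.
\]
\end{proposition}

\begin{proof}
We may assume that $k=\sxc(K)$ is finite.
The set $\mathcal X=\Omega\cap K$ is nonempty by (1).
Take $F_i$ and $G_y$ as in Lemma \ref{lem:factor}.
Define $G(y)=G_y$ for $y\in\mathcal X$ and $G(y)=0$ for $y\in\Omega\setminus\mathcal X$.
Then $\|G\|_2\le k+1$ and
\[
\tr F_iG(y)=\ell_i(y)-e_i(y),
\]
where $e_i$ agrees with $\ell_i$ on $\Omega\setminus\mathcal X$ and vanishes on $\mathcal X$.
Let $Q=(T_\rho G)^{\le2d}$. By linearity,
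\[
\tr F_iQ(z)=\ell_i(\rho z)-(T_\rho e_i)^{\le2d}(z)\quad\text{for }z\in\Omega .
\]
By (1) and (3), every Fourier coefficient of $e_i$ has absolute value at most $\gamma/(2D(2d))$.
Hence the last term has absolute value at most $\gamma/2$, and (4) gives
\[
\E_{i\in I}\tr F_iQ(z_i)\le-\gamma/2 .
\]

Let $H$ be the function given by Theorem \ref{thm:approx}.
Since $\tr F_iH(z_i)\ge0$ and $\|F_i\|\le1$, we have
\[
\gamma/2\le\E_{i\in I}\tr F_i\big(H(z_i)-Q(z_i)\big)\le\E_{i\in I}\|H(z_i)-Q(z_i)\| .
\]
Now $H-Q=(H-T_\rho G)^{\le2d}$. Applying (2) to each entry of this function, we obtain
\[
\gamma^2/4\le2\|H-Q\|_2^2\le2\|H-T_\rho G\|_2^2\le2^{1-d}e^{16\rho^4n}(k+1)^2 .
\]
Since $\sqrt8<3$, the assertion follows.
\end{proof}

\section{Lifts of Voronoi cells}\label{Sect4}

In this section, we verify the conditions of Proposition \ref{prop:criterion} for a Voronoi cell.
We fix the constants
\[
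\rho=10^{-4},\qquad\kappa=10^{-3}\rho^2=10^{-11},\qquad\gamma=\rho^2/640,\qquad
a=(1-\rho^2/8)^{1/2},
\]
and we set
\[
A=e^{\kappa n},\qquad d=\lceil32\rho^4n\rceil,\qquad D=D(4d).
\]
The dimension $n$ is assumed to exceed a sufficiently large absolute constant.
Then $4d\le\delta n$ with $\delta=129\rho^4$, and so
\begin{equation}\label{eq:D}
D\le(e/\delta)^{\delta n}\le\exp(10^{-4}\rho^2n).
\end{equation}

\subsection{A cube near the boundary of the cell}\label{Sect4.1}

Let $O$ be a Haar random orthogonal matrix, and let $s$ be uniform in $[-1/2,1/2]$ and
independent of $O$. We consider the random similarity $g=e^{s/n}O$.

\begin{lemma}\label{lem:average}
Let $L$ be a lattice of covolume one such that $L$ and $L^\circ$ are $A$-bounded.
Then for any measurable $\varphi:\R^n\to[0,\infty)$,
\[
\E_g\sum_{v\in gL\setminus\{0\}}\varphi(v)\le2A\int\varphi,\qquad
\E_g\sum_{w\in(gL)^\circ\setminus\{0\}}\varphi(w)\le2A\int\varphi .
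\]
\end{lemma}

\begin{proof}
For $v\ne0$, the law of $gv$ is rotation invariant, and
$\log\vol B(|gv|)=s+\log\vol B(|v|)$.
Thus $gv$ has density $1/\vol B(|x|)$ on the shell $e^{-1/(2n)}|v|\le|x|\le e^{1/(2n)}|v|$.
The sum of these densities over $v\in L\setminus\{0\}$ is at most
\[
\frac{N_L(e^{1/(2n)}|x|)}{\vol B(|x|)}\le e^{1/2}A\le2A .
\]
This proves the first inequality.
The second follows in the same way, for $(gL)^\circ=e^{-s/n}OL^\circ$ and $-s$ has the same law
as $s$.
\end{proof}

For $x\in\R^n$, we define an affine map $\iota_x:\R^n\to\R^n$ by
\[
\iota_x(y)=x+\frac{\rho R}{4\sqrt n}\,y .
\]
We also set
\[
W=\Big\{u\in\R^n\ \Big|\ |u|^2\le\Big(1+\frac{3\rho^2}{16}\Big)R^2,\quad
|u|_1\ge\frac34R\sqrt n\Big\}.
\]
Let $u$ be uniform in the ball given by the first of these two conditions.
As $n\to\infty$, the probability that $|u|\ge R$ tends to one, and $|u|_1/(|u|\sqrt n)$ tends in
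probability to $\sqrt{2/\pi}>3/4$ by the law of large numbers for Gaussian vectors.
Hence $W$ contains at least half of the ball, and
\begin{equation}\label{eq:W}
a^n\vol W\ge\frac12\Big(\Big(1-\frac{\rho^2}{8}\Big)\Big(1+\frac{3\rho^2}{16}\Big)\Big)^{n/2}
\ge\frac12e^{\rho^2n/40}.
\end{equation}
For $u\in\R^n$, let $\sgn u\in\Omega$ be the vector of signs of the coordinates of $u$,
where the sign of $0$ is taken to be $1$.

\begin{proposition}\label{prop:position}
Let $L$ be a lattice of covolume one such that $L$ and $L^\circ$ are $A$-bounded.
Then there are a similarity $g$ and a point $x\in\R^n$ for which the following assertions hold.
\begin{enumerate}
\item[(1)] $(1-9\rho^2/64)R^2\le|x|^2\le R^2$.
\item[(2)] $\PP_{y\in\Omega}(\iota_x(y)\notin V(gL))\le\gamma/(2D)$.
\item[(3)] The set $I=gL\cap(x+W)$ is nonempty, and the points $z_v=\sgn(v-x)$ satisfy
$\E_{v\in I}\,q(z_v)^2\le2\|q\|_2^2$ for every $q:\Omega\to\R$ of degree at most $2d$.
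\end{enumerate}
\end{proposition}

\begin{proof}
Let $g$ be the random similarity above, and let $x$ be uniform in $B(aR)$ and independent of $g$.
We show that each assertion fails with probability $o(1)$, uniformly in $L$.
For (1), the probability of failure is $((1-9\rho^2/64)/(1-\rho^2/8))^{n/2}$.

For (2), let $y\in\Omega$ be uniform and independent of $g$ and $x$. We have
\[
|\iota_x(y)|^2\le\Big(1-\frac{\rho^2}{16}\Big)R^2+\frac{\rho R}{2\sqrt n}\la x,y\ra .
\]
This exceeds $(1-\rho^2/32)R^2$ only if $\la x,y\ra>\rho R\sqrt n/16$.
By Hoeffding's inequality, the latter event has probability at most $e^{-\rho^2n/512}$.
On the other hand, Lemma \ref{lem:average}, applied to the ball with center $\xi$ and radius
$|\xi|$, shows that
\begin{equation}\label{eq:outside}
\PP_g(\xi\notin V(gL))\le2A(|\xi|/R)^n
\end{equation}
for any fixed $\xi\in\R^n$. Therefore
\[
\PP_{g,x,y}(\iota_x(y)\notin V(gL))\le e^{-\rho^2n/512}+2Ae^{-\rho^2n/64}
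\le3Ae^{-\rho^2n/512}.
\]
By Markov's inequality, (2) fails with probability at most $6\gamma^{-1}ADe^{-\rho^2n/512}$.
This is $o(1)$ by \eqref{eq:D}, since $10^{-3}+10^{-4}<1/512$.

We turn to (3). For $U\subset[n]$, let $f_U(u)=\chi_U(\sgn u)$ for $u\in W$ and $f_U(u)=0$
otherwise. Set
\[
Z_U=\sum_{v\in gL}f_U(v-x)=\sum_{v\in I}\chi_U(z_v),\qquad
m_U=\frac{\widehat{f_U}(0)}{\det gL}.
\]
Since $W$ is invariant under changes of sign of the coordinates, $m_U=0$ for $U\ne\emptyset$.
Since $1/2\le\det gL\le2$, we have $m_\emptyset\ge\frac12\vol W$.
The density of $x$ is at most $a^{-n}$.
Hence \eqref{eq:poisson}, Lemma \ref{lem:average} and Plancherel's theorem give
\[
\E_{g,x}\big[\mathbf 1_{x\in V(gL)}(Z_U-m_U)^2\big]
\le2a^{-n}\,\E_g\sum_{w\in(gL)^\circ\setminus\{0\}}|\widehat{f_U}(w)|^2
\le4Aa^{-n}\vol W .
\]
By \eqref{eq:outside}, the probability that $x\notin V(gL)$ is at most $2Aa^n$.
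It follows from Chebyshev's inequality that the statement
\begin{equation}\label{eq:bias}
|Z_U-m_U|\le\frac{m_\emptyset}{2D}\quad\text{for all }U\text{ with }|U|\le4d
\end{equation}
fails with probability at most
\[
2Aa^n+\frac{64AD^3}{a^n\vol W}\le2Ae^{-\rho^2n/16}+128AD^3e^{-\rho^2n/40}=o(1),
\]
where we used \eqref{eq:W} and \eqref{eq:D}.

Suppose that \eqref{eq:bias} holds.
Then $|I|=Z_\emptyset\ge m_\emptyset/2>0$, and $|Z_U|\le|I|/D$ for $1\le|U|\le4d$.
For $q=\sum_{|S|\le2d}c_S\chi_S$, which has at most $D$ terms, we obtain
\[
\E_{v\in I}\,q(z_v)^2=\sum_{S,S'}c_Sc_{S'}\frac{Z_{S\triangle S'}}{|I|}
\le\sum_Sc_S^2+\frac1D\Big(\sum_S|c_S|\Big)^2\le2\|q\|_2^2 .
\]
Thus (3) holds.
\end{proof}

\subsection{The lower bound}\label{Sect4.2}

Combining Propositions \ref{prop:criterion} and \ref{prop:position}, we arrive at our main estimate.

\begin{theorem}\label{thm:main}
Let $\kappa=10^{-11}$ and let $n$ be sufficiently large.
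Let $L\subset\R^n$ be a lattice of covolume one such that $L$ and $L^\circ$ are
$e^{\kappa n}$-bounded.
Then every convex set $K$ with $V(L)\subset K\subset(1+\kappa)V(L)$ satisfies
\[
\sxc(K)\ge\exp(10^{-16}n).
\]
\end{theorem}

\begin{proof}
Take $g$, $x$, $I$ and $z_v$ as in Proposition \ref{prop:position}.
We apply Proposition \ref{prop:criterion} to $K'=\iota_x^{-1}(gK)$ and the affine functions
\[
\ell_v(y)=\frac{(1+\kappa)|v|^2-2\la v,\iota_x(y)\ra}{10R^2},\qquad v\in I .
\]
Since $gK\supset V(gL)$ and $D(2d)\le D$, conditions (1) and (2) of that proposition follow from
Proposition \ref{prop:position} (2) and (3).
Since $gK\subset(1+\kappa)V(gL)$, we have $\ell_v\ge0$ on $K'$.
Moreover, $|v|\le2.01R$ for $v\in I$ and $|\iota_x(y)|\le1.01R$ for $y\in\Omega$.
Thus $|\ell_v|\le1$ on $\Omega$, and condition (3) holds.

To check condition (4), write $v=x+u$ with $u\in W$. Then $\la u,z_v\ra=|u|_1$ and
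\[
|v|^2-2\la v,\iota_x(\rho z_v)\ra
=|u|^2-|x|^2-\frac{\rho^2R}{2\sqrt n}\big(|u|_1+\la x,z_v\ra\big).
\]
Proposition \ref{prop:position} (3) for $q(z)=\la x,z\ra$ gives
$\E_{v\in I}|\la x,z_v\ra|\le\sqrt2\,R$.
Using the definition of $W$ and Proposition \ref{prop:position} (1), we find that
\[
\E_{v\in I}\big[|v|^2-2\la v,\iota_x(\rho z_v)\ra\big]
\le\Big(\frac3{16}+\frac9{64}-\frac38+\frac1{\sqrt{2n}}\Big)\rho^2R^2
\le-\frac{\rho^2R^2}{32}.
\]
Since $\kappa|v|^2\le5\kappa R^2\le\rho^2R^2/64$, it follows that
$\E_{v\in I}\,\ell_v(\rho z_v)\le-\rho^2/640=-\gamma$.

We conclude that
\[
\sxc(K)+1=\sxc(K')+1\ge\frac\gamma3\exp\big((16\log2-8)\rho^4n\big)
\ge\frac\gamma3e^{3\rho^4n}.
\]
As $\rho^4=10^{-16}$, the assertion holds for large $n$.
\end{proof}

\begin{remark}
We have not tried to optimize the constants. However, the factor $1+\kappa$ cannot be replaced
by an arbitrary constant.
The hypothesis implies that $\lambda_1(L)$ and $\lambda_1(L^\circ)$ are at least $e^{-\kappa}R$.
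By \eqref{eq:R} and \eqref{eq:transference}, the ball $K=B(\mu(L))$ then satisfies
$V(L)\subset K\subset18V(L)$, and a ball has a spectrahedral lift of size $n+1$.
\end{remark}

\section{Random lattices}\label{Sect5}

In this section, we show that a random lattice satisfies the hypothesis of
Theorem \ref{thm:main}. We keep the value $\kappa=10^{-11}$.

\subsection{From mean values to boundedness}\label{Sect5.1}

Only the first moments of the counting functions are needed.

\begin{lemma}\label{lem:markov}
Let $n$ be sufficiently large, and let $L\subset\R^n$ be a random lattice of covolume one such that
\begin{equation}\label{eq:mean}
\E N_L(r)\le n\vol B(r),\qquad\E N_{L^\circ}(r)\le n\vol B(r)\qquad\text{for }r\ge R/2 .
\end{equation}
Then $L$ and $L^\circ$ are both $e^{\kappa n}$-bounded with probability at least
$1-e^{-\kappa n/2}$.
\end{lemma}

\begin{proof}
Let $r_j=e^{j/n}R/2$ and $j_0=\lceil3n\log n\rceil$. Then $r_{j_0}\ge n^2/R$.
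By Markov's inequality, outside an event of probability at most
\[
2n2^{-n}+2j_0ne^{1-\kappa n}\le e^{-\kappa n/2},
\]
both $\Lambda=L$ and $\Lambda=L^\circ$ satisfy
\[
N_\Lambda(r_0)=0,\qquad N_\Lambda(r_j)\le e^{\kappa n-1}\vol B(r_j)\quad(1\le j\le j_0).
\]
Since $\vol B(r_j)=e\vol B(r_{j-1})$, these inequalities give
$N_\Lambda(r)\le e^{\kappa n}\vol B(r)$ for $r\le r_{j_0}$.

Let $r>r_{j_0}$. Since $\lambda_1(\Lambda^\circ)>R/2$, we have $\mu(\Lambda)\le n/R\le r/n$ by
\eqref{eq:transference}.
The translates of $V(\Lambda)$ by the points of $\Lambda\cap B(r)$ have disjoint interiors and
lie in $B(r+r/n)$.
Hence $N_\Lambda(r)\le e\vol B(r)$, which completes the proof.
\end{proof}

\subsection{Three models}\label{Sect5.2}

We consider the following random lattices of covolume one.
\begin{enumerate}
\item[(a)] $L$ is distributed according to the invariant probability measure on
$SL_n(\R)/SL_n(\Z)$.
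\item[(b)] $n$ is divisible by $8$, and $L$ is a positive definite even unimodular lattice
whose isometry class is chosen with probability inversely proportional to the order of its
isometry group.
\item[(c)] $p\ge n^n$ is a prime, and $L=p^{-1/n}\Lambda$, where $\Lambda$ is uniform among the
sublattices of $\Z^n$ of index $p$ (cf.\ \cite{GoldsteinMayer03}).
\end{enumerate}

\begin{lemma}\label{lem:models}
For sufficiently large $n$, condition \eqref{eq:mean} holds in each of the models
{\rm(a)}, {\rm(b)} and {\rm(c)}.
\end{lemma}

\begin{proof}
In the case (a), Siegel's mean value theorem \cite{Siegel45} states that $\E N_L(r)=\vol B(r)$,
and $L^\circ$ has the same distribution as $L$.

In the case (b), we have $L^\circ=L$. Let $h=n/2\ge4$.
By Siegel's theorem, the mean of the theta series of $L$ is the Eisenstein series of weight $h$
(see \cite[Chapter VII]{Serre73}).
That is, the mean number of vectors $v\in L$ with $|v|^2=2j$ is
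\[
\frac{(2\pi)^h}{\Gamma(h)\zeta(h)}\sum_{t\mid j}t^{h-1}
\le\frac{2(2\pi)^h}{\Gamma(h)}\,j^{h-1}\qquad(j\ge1).
\]
Summing over $1\le j\le r^2/2$, we obtain
$\E N_L(r)\le2(\pi r^2)^h/\Gamma(h)=n\vol B(r)$.

In the case (c), let $r\ge R/2$ and $b\ge n$. Note that $r\ge\sqrt n/10$ by \eqref{eq:R}.
By placing a unit cube about each integer point, we see that
\begin{equation}\label{eq:cube1}
N_{\Z^n}(br)\le\vol B(br+\sqrt n/2)\le e^5b^n\vol B(r).
\end{equation}
We also have
\begin{equation}\label{eq:cube2}
N_{b\Z^n}(r)\le\vol B(r).
\end{equation}
Indeed, the left hand side vanishes if $r<n$, and otherwise it is at most
$\vol B(r/n+\sqrt n/2)$.
Now $\Lambda$ is the inverse image in $\Z^n$ of a uniform hyperplane in $\F_p^n$, and
$p\Lambda^\circ$ is the inverse image of a uniform line.
A fixed vector of $\Z^n\setminus p\Z^n$ lies in $\Lambda$ with probability at most $p^{-1}$, and
in $p\Lambda^\circ$ with probability at most $p^{1-n}$.
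Set $b_1=p^{1/n}$ and $b_2=p^{1-1/n}$, both of which are at least $n$.
Then $L=b_1^{-1}\Lambda$ and $L^\circ=b_2^{-1}(p\Lambda^\circ)$, so that
\begin{align*}
\E N_L(r)&\le b_1^{-n}N_{\Z^n}(b_1r)+N_{b_2\Z^n}(r),\\
\E N_{L^\circ}(r)&\le b_2^{-n}N_{\Z^n}(b_2r)+N_{b_1\Z^n}(r).
\end{align*}
By \eqref{eq:cube1} and \eqref{eq:cube2}, both means are at most $(e^5+1)\vol B(r)$.
\end{proof}

\begin{theorem}\label{thm:random}
Let $\kappa=10^{-11}$, let $n$ be sufficiently large, and let $L\subset\R^n$ be a random lattice
in one of the models {\rm(a)}, {\rm(b)} and {\rm(c)}.
Then with probability at least $1-e^{-\kappa n/2}$,
\[
\exp(10^{-16}n)\le\sxc(V(L))\le\xc(V(L))\le2(2^n-1),
\]
and the same lower bound holds for $\sxc(K)$ whenever $K$ is a convex set with
$V(L)\subset K\subset(1+\kappa)V(L)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:markov} and \ref{lem:models}, the hypothesis of Theorem \ref{thm:main} holds
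with the stated probability. This gives the lower bounds.
The remaining inequalities are \eqref{eq:upper}.
\end{proof}

\end{document}
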